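\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Weak Mixing of Polyhedral Billiards, with Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the billiard flow in a polyhedron of any dimension is weakly mixing for the Liouville measure if and only if the linear reflections in its faces generate an infinite irreducible group. Correlations of Lipschitz functions then decay, on average, like a power of $\log T$. This rate holds for every such polyhedron of dimension at least three, and for every polygon with a Diophantine angle. Both results follow from a logarithmic modulus of continuity for spectral measures of the frame flow on a space glued from convex polytopes. That estimate comes from averaging, over many scales, smoothings of a function along tubes which avoid the singular set.
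\end{abstract}

\maketitle

\section{Introduction}

Billiards with flat walls are mechanical systems without hyperbolicity, and it is a classical problem to decide which of them are ergodic \cite{MT}, \cite{Gut}. We consider this problem in every dimension $d\geq 2$. A \emph{polyhedron} is a set $P\subset\R^d$ which has connected interior and is a finite union of $d$-dimensional compact convex polytopes. It need not be convex or simply connected. Let $\Gamma_P\subset O(d)$ be the group generated by the linear parts of the reflections in the $(d-1)$-dimensional faces of $P$. Our first result is the following.

\begin{thm}\label{thm:billiard}
For every polyhedron $P\subset\R^d$, $d\geq2$, the following are equivalent:
\begin{enumerate}
\item the billiard flow in $P$ is weakly mixing;
\item the billiard flow in $P$ is ergodic;
\item $\Gamma_P$ is infinite and acts irreducibly on $\R^d$.
\end{enumerate}
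\end{thm}

In the plane, condition (3) says that some two sides make an angle which is not a rational multiple of $\pi$.

Here the billiard flow $F^t$ acts on pairs $(x,v)\in P\times S^{d-1}$. The point $x$ moves with velocity $v$, and $v$ is reflected when $x$ meets a face. Orbits which reach a face of codimension two form a null set and are discarded. All statements refer to the Liouville measure, the normalized product of the volumes on $P$ and on $S^{d-1}$. We write $\|\cdot\|$ for the $L^2$ norm, and $\|h\|_{\Lip}$ for the sum of the supremum of $|h|$ and the Lipschitz constant of $h$. Weak mixing holds with a rate.

\begin{thm}\label{thm:rate}
Let $P\subset\R^d$ be a polyhedron and let $h$ be a Lipschitz function on $P\times S^{d-1}$ with zero mean. Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item $d\geq3$ and $\Gamma_P$ is infinite and irreducible. Set $\nu=1/9$.
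\item $d=2$ and two sides make an angle $\pi\alpha$, where for some $c,\beta>0$ we have $\dist(k\alpha,\Z)\geq ck^{-\beta}$ for all $k\geq1$. Set $\nu=1/(8+6\beta)$.
\item $P$ is arbitrary and $\int_Ph(x,v)\,dx=0$ for all $v$. Set $\nu=1/8$.
\end{enumerate}
Then for all $T\geq2$, all $\lambda\in\R$ and all $f$ with $\|f\|\leq1$,
$$
\frac1T\int_0^T|\ip{h\circ F^t}{f}|^2dt+\Big\|\frac1T\int_0^Te^{-i\lambda t}\,h\circ F^t\,dt\Big\|^2\leq \frac{C\|h\|_{\Lip}^2}{(\log T)^{\nu}}\,.
$$
The constant $C$ depends only on $P$ (and on $c,\beta$ in case (b)).
\end{thm}

Case (a) requires no arithmetic condition. Case (b) covers almost every polygon, and case (c) covers all zero mean Lipschitz functions of the position, in every table. Here are some concrete consequences.

\begin{cor}\label{cor:examples}
The following systems are weakly mixing.
\begin{enumerate}
\item The billiard flow in each Platonic solid other than the cube, and in the regular simplex of each dimension $d\geq3$.
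\item The motion, at fixed positive energy, of $N$ point masses $m_1,\dots,m_N$ (in this order) on a segment, which collide elastically with each other and with the endpoints, provided that $N\geq 2$ and $m_1/m_2$ is a rational number other than $1/3$, $1$, $3$.
\item The same motion for each $N\geq3$ and all but finitely many values of $(m_1:\dots:m_N)$.
\end{enumerate}
\end{cor}

S.~Kerckhoff, H.~Masur and J.~Smillie \cite{KMS} proved ergodicity for a dense $G_\delta$ set of polygons, and Ya.~Vorobets \cite{Vo} proved it under an explicit condition of very fast rational approximation of the angles. J.~Chaika and G.~Forni \cite{CF} proved weak mixing for a dense $G_\delta$ set of polygons. These three results rest on approximation by rational tables. For rational tables much is known on the invariant surfaces: F.~Arana-Herrera, Chaika and Forni \cite{ACF} determined when the flow is weakly mixing in almost every direction, and J.~Athreya and Forni \cite{AtF} proved power law bounds for ergodic averages. In dimension three, linear flows on prisms are studied in \cite{ABHH}.

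The closest earlier work consists of two recent preprints of OpenAI \cite{O1}, \cite{O2}. They prove ergodicity and weak mixing for every \emph{triangle} with an irrational angle, using the Fourier analysis on flat surfaces of Forni and N.~Moll \cite{FM}. Their analytic argument uses little about triangles, and we regard the case $d=2$ of Theorem~\ref{thm:billiard} as essentially within its reach. That argument is two-dimensional and passes through two successive weak limits, so it gives no rate. The contributions of the present paper are the case $d\geq3$, where we know of no earlier example of an ergodic polyhedron, and the rates, which to our knowledge are new for irrational triangles as well. Section~\ref{subsec:outline} says which ideas we take from \cite{O1}, \cite{O2}.

Theorems \ref{thm:billiard} and \ref{thm:rate} come from results on \emph{flat complexes}, that is, spaces obtained by gluing convex polytopes along their facets. Polyhedra, flat cone surfaces and translation surfaces are examples. A flat complex $M$ has a holonomy group $\Gamma\subset O(d)$, and a \emph{frame flow} on pairs $(x,g)$, where $x\in M$ and $g\in O(d)$ is an orthonormal frame whose first vector is the velocity. Precise definitions are in Section~\ref{sec:background}. Let $\II$ be the space of $L^2$ functions $\psi$ of $g$ alone such that $\psi(\gamma g)=\psi(g)$ for all $\gamma\in\Gamma$. These functions are invariant under the flow.

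\begin{thm}\label{thm:eigen}
On any flat complex, every $L^2$ eigenfunction of the frame flow belongs to $\II$.
\end{thm}

This in turn follows from a bound on the spectral measures $\sigma_h$ of the frame flow. For $0<\rho\leq1$, let $\ell(\rho)\geq1$ be the least integer such that the words of length at most $\ell(\rho)$ in the generators of $\Gamma$ are $\rho$-dense in the closure $\overline\Gamma$. It is finite by compactness.

\begin{thm}\label{thm:main}
For every flat complex there is $C>0$ such that, for every Lipschitz function $h\perp\II$ and all $\lambda\in\R$, $T\geq2$ and $\rho\in(0,1]$,
$$
\sigma_h\Big(\Big[\lambda-\frac1T,\lambda+\frac1T\Big]\Big)\leq C\|h\|^2_{\Lip}\Big(\rho^2+\frac{\ell(\rho)^{3/2}}{(\log T)^{1/8}}\Big).
$$
If $\int_Mh(x,g)\,dx=0$ for all $g$, the right side can be replaced by $C\|h\|^2_{\Lip}(\log T)^{-1/8}$.
\end{thm}

For a translation surface $\Gamma$ is trivial. In that case Theorem~\ref{thm:main} is a quantitative form of \cite[Theorem 1.3]{CF}, which says that a given $\lambda\neq0$ is an eigenvalue only for a null set of directions. Our proof does not use Teichm\"uller dynamics.

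\subsection{Organization of the paper}
Section~\ref{subsec:open} lists some questions that we leave open. Section~\ref{sec:background} introduces flat complexes, their frame flows and the Fourier modes, and ends with an outline of the argument. Section~\ref{sec:smooth} constructs the smoothing along tubes. Section~\ref{sec:prep} contains two inequalities for smooth functions and some standard spectral facts. The central estimate is Proposition~\ref{prop:key} in Section~\ref{sec:key}. We prove Theorems \ref{thm:main} and \ref{thm:eigen} in Section~\ref{sec:main proof}, and the results on billiards in Section~\ref{sec:billiard}.

\subsection{Open questions}\label{subsec:open}
Our estimates concern time averages, and they do not prove mixing for any table.

\begin{ques}
Is the billiard flow mixing whenever it is ergodic? See \cite{CP} for numerical evidence in triangles.
\end{ques}

\begin{ques}
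We do not expect the exponents in Theorem~\ref{thm:rate} to be optimal. Can $\log T$ be replaced by $T$, with some exponent $\nu>0$, for almost every table? Is there a table as in (a) or (b) for which it cannot?
\end{ques}

\section{Background}\label{sec:background}

\begin{defin}
A \emph{flat complex} $M$ consists of finitely many $d$-dimensional compact convex polytopes in $\R^d$, called \emph{cells} and regarded as disjoint, an involution $\Phi\mapsto\Phi'$ of the set of their facets, and isometries $\tau_\Phi$ of $\R^d$ with linear parts $\gamma_\Phi$, such that:
\begin{itemize}
\item $\tau_\Phi(\Phi)=\Phi'$ and $\tau_{\Phi'}=\tau_\Phi^{-1}$;
\item if $\Phi$, $\Phi'$ are facets of the cells $\Delta$, $\Delta'$, then $\tau_\Phi(\Delta)$ and $\Delta'$ lie on opposite sides of $\Phi'$;
\item if $\Phi'=\Phi$, then $\tau_\Phi$ is the reflection in the hyperplane of $\Phi$;
\item any two cells are joined by a chain of cells glued along facets with $\gamma_\Phi=\mathrm{Id}$.
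\end{itemize}
The \emph{holonomy group} $\Gamma$ is generated by the symmetric set $S$ consisting of $\mathrm{Id}$ and all the $\gamma_\Phi$.
\end{defin}

The last condition is a normalization. For a connected gluing it can be arranged by rotating or reflecting the cells along a spanning tree.

A polyhedron $P$ gives a flat complex as follows. The hyperplanes spanned by the facets of the polytopes that define $P$ cut it into convex cells. A facet of a cell is either a facet of a second cell, and then we take $\tau_\Phi=\mathrm{Id}$, or it lies in $\partial P$, and then we take $\Phi'=\Phi$. The last condition holds because the interior of $P$ stays connected when finitely many subspaces of codimension two are removed. For this complex $\Gamma=\Gamma_P$.

From now on $M$ is a fixed flat complex. The letter $C$ denotes positive constants which depend only on $M$ and may change from line to line. Inner products are linear in the first variable.

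Let $G=O(d)$, with the bi-invariant distance given by the operator norm. For a cell $\Delta$, let $\Sigma_\Delta$ be the union of its faces of codimension two. The \emph{frame manifold} is
$$
\FF=\Big(\bigsqcup_\Delta(\Delta\setminus\Sigma_\Delta)\times G\Big)\Big/\sim\,,\qquad (x,g)\sim(\tau_\Phi x,\gamma_\Phi g)\ \text{ for }x\in\Phi.
$$
The gluing is a fixed point free involution of the boundary, so $\FF$ is a smooth manifold without boundary. Charts across $\Phi$ are obtained by placing $\tau_\Phi^{-1}(\Delta')$ next to $\Delta$. Let $\mu$ be the probability measure on $\FF$ proportional to the product of the Lebesgue and Haar measures. The vector fields
$$
B_j=\sum_{k=1}^d g_{kj}\,\partial_{x_k}\,,\qquad j=1,\dots,d,
$$
move $x$ in the direction $ge_j$ and keep $g$ fixed. They are compatible with the gluing. Hence they are smooth on $\FF$, they commute, and they preserve $\mu$, though in general they are not complete. The group $G$ acts smoothly on $\FF$ by right multiplication of $g$, and this action preserves $\mu$.

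The \emph{frame flow} $F^t$ is the flow of $X:=B_1$. It is defined for all times almost everywhere (Lemma~\ref{lem:tubes}). For a polyhedron, the map $(x,g)\mapsto(x,ge_1)$ is a measure preserving factor map onto the billiard flow. The spectral measure of $h\in L^2(\FF)$ is defined by
$$\ip{h\circ F^t}{h}=\int_\R e^{it\xi}d\sigma_h(\xi).$$

We call $h$ \emph{Lipschitz} if it is Lipschitz on each $\Delta\times G$, with no compatibility required across facets, and we let $\|h\|_\Lip$ be the largest of its norms on these sets. Let $\bar h(g)$ be the average of $h(x,g)$ over $x\in M$, and write $L_\gamma\psi(g)=\psi(\gamma g)$. The orthogonal projection of $h$ on $\II$ is
\begin{equation}\label{eq:proj}
\int_{\overline\Gamma}L_\gamma\bar h\,d\gamma\,,
\end{equation}
where $d\gamma$ is the Haar probability measure. It is Lipschitz if $h$ is.

Fix $j\in\{2,\dots,d\}$ and put $Y=B_j$. Let $r_\theta\in G$ be the rotation of the plane spanned by $e_1,e_j$ with $r_\theta e_1=\cos\theta\, e_1+\sin\theta\, e_j$. The \emph{Fourier modes} of $u\in L^2(\FF)$ are the mutually orthogonal functions
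$$
u_m(x,g)=\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}u(x,gr_\theta)\,d\theta\,,\qquad m\in\Z.
$$
Let $\Pi_mu=\sum_{k\geq m}u_k$. The maps $u\mapsto u_m$ and $\Pi_m$ preserve $C_c^\infty(\FF)$. Define
$$
\eta_\pm=\tfrac12(X\mp iY),\qquad\text{so that}\qquad X=\eta_++\eta_-,\quad -iY=\eta_+-\eta_-.
$$
If $R_\theta u(x,g)=u(x,gr_\theta)$, then $R_\theta X=(\cos\theta\,X+\sin\theta\,Y)R_\theta$ and $R_\theta Y=(-\sin\theta\,X+\cos\theta\,Y)R_\theta$. Hence $R_\theta\eta_\pm=e^{\pm i\theta}\eta_\pm R_\theta$. On $C_c^\infty(\FF)$ the operators $X$ and $Y$ commute and are skew-symmetric. So for $u,u'\in C_c^\infty(\FF)$,
\begin{equation}\label{eq:eta}
\begin{gathered}
\eta_\pm u_m=(\eta_\pm u)_{m\pm1},\qquad \ip{\eta_+u}{u'}=-\ip{u}{\eta_-u'},\\
\|\eta_+u\|^2=\|\eta_-u\|^2=\tfrac14\big(\|Xu\|^2+\|Yu\|^2\big).
\end{gathered}
\end{equation}
For $d=2$ these are the operators of Guillemin and Kazhdan \cite{GK}. They were used on flat surfaces in \cite{Fo97} and \cite{FM}.

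\smallskip\noindent\textbf{Notation:} For $\lambda\in\R$ and $u\in C_c^\infty(\FF)$ let $X_\lambda=X-i\lambda$ and
$$
D_m(u)=\|\eta_+u_m\|^2,\qquad E_m(u)=\re\ip{\Pi_mX_\lambda u}{-iYu}.
$$
We call $E_m(u)$ the \emph{flux}. Both quantities depend on the choice of $j$. We set
$$
\Theta(u)=\max_{2\leq j\leq d}\ \sup_{m\in\Z}D_m(u)^{1/2}.
$$

\subsection{Outline of proof}\label{subsec:outline}
Suppose that $\sigma_h$ gives mass $a$ to an interval of radius $1/T$ about $\lambda$. We build $u\in C_c^\infty(\FF)$ which has inner product at least $a/4$ with $h$ and has small flux. Small flux forces $\Theta(u)$ to be small (Lemma~\ref{lem:flux}). A Poincar\'e inequality then shows that $u$ is nearly orthogonal to $h$ (Lemma~\ref{lem:poincare}). So $a$ is small.

To build $u$ we smooth a spectral projection of $h$ along tubes of length $T'$ and width $\delta/T'$. The singular set has codimension two, so in every dimension we lose only a set of measure $O(\delta)$. A single smoothing has flux which is bounded but not small. We therefore average $n\approx\log T$ smoothings with dyadic lengths $T'$. Their mixed derivatives are almost orthogonal, and the flux of the average is $O(n^{-1/2})$.

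Three ingredients come from the work of OpenAI on triangles \cite{O1}, \cite{O2}. These are the telescoping identity \eqref{eq:telescope}, the use of long orbit segments whose length and clearance have a fixed product, and the integration by parts which moves $Y$ onto $X_\lambda u$. We add three more. Passing to frames lets the planar identity act in any dimension. Averaging over scales replaces the weak limits of those papers. Finally, the convexity inequality \eqref{eq:convex} gives bounds for approximate eigenfunctions, uniformly in $\lambda$. No result of \cite{O1}, \cite{O2} is assumed below.

\section{Making functions smooth}\label{sec:smooth}

This section defines convolution along tubes. We start with balls.

\begin{lem}\label{lem:balls}
For $0<\epsilon\leq1$ there is an open set $U_\epsilon\subset\FF$ with $\mu(\FF\setminus U_\epsilon)\leq C\epsilon^2$ and the following property. For each $z\in U_\epsilon$ there is a smooth map $w\mapsto z\cdot w$ from the ball $\{|w|<3\epsilon\}\subset\R^d$ to $\FF$ such that
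\begin{equation}\label{eq:develop}
z\cdot0=z,\qquad \partial_{w_j}(z\cdot w)=B_j(z\cdot w)\quad\text{for }1\leq j\leq d.
\end{equation}
\end{lem}

\begin{proof}
There is $c>0$ such that, whenever $\Phi\neq\Psi$ are facets of a cell and $p\in\Phi$, the distance $l(p)$ from $p$ to the hyperplane of $\Psi$ is at least $c\dist(p,\partial\Phi)$. Indeed, $l$ is affine and non-negative on $\Phi$, and positive at some fixed point $p_0\in\Phi$. Extend the segment from $p_0$ to $p$ until it leaves $\Phi$. This gives $l(p)\geq l(p_0)\dist(p,\partial\Phi)/\operatorname{diam}\Phi$.

Let $A=3+7/c$, and let $U_\epsilon$ be the set of $(x,g)$ such that $x$ is interior to a cell $\Delta$ and $\dist(x,\Sigma_\Delta)>A\epsilon$. The measure bound holds because $\Sigma_\Delta$ has codimension two.

Let $z=(x,g)\in U_\epsilon$. If $B(x,3\epsilon)\subset\Delta$, put $z\cdot w=(x+gw,g)$. Otherwise some facet $\Phi$ of $\Delta$ contains a point $p$ with $|p-x|\leq3\epsilon$, and $\dist(p,\partial\Phi)\geq7\epsilon/c$. Then $B(p,6\epsilon)$ meets no facet hyperplane of $\Delta$ or of $\tau_\Phi^{-1}(\Delta')$ except that of $\Phi$. Since $B(x,3\epsilon)\subset B(p,6\epsilon)$, the same formula defines $z\cdot w$ in the chart across $\Phi$.
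\end{proof}

For $T\geq1$ and $0<\epsilon\leq1$ let $\Omega(T,\epsilon)$ be the open set of $z$ such that $F^{k\epsilon}z$ is defined and lies in $U_\epsilon$ for all integers $k$ with $|k|\leq T/\epsilon+1$. Let
$$
Q(T,\epsilon)=\{(s,y)\in\R\times\R^{d-1}:|s|<T,\ |y|<\epsilon\}.
$$

\begin{lem}\label{lem:tubes}
Let $\Omega=\Omega(T,\epsilon)$ and $Q=Q(T,\epsilon)$. Then $\mu(\FF\setminus\Omega)\leq CT\epsilon$. In particular, almost every orbit is defined for all times.

There is a smooth map $(z,w)\mapsto z\cdot w$ from $\Omega\times Q$ to $\FF$ which satisfies \eqref{eq:develop}. For each $w\in Q$, the map $z\mapsto z\cdot w$ is a measure preserving diffeomorphism of $\Omega$ onto an open set.
\end{lem}

\begin{proof}
If $z\notin\Omega$, choose $k$ violating the condition with $|k|$ minimal. By Lemma~\ref{lem:balls} and minimality, $F^{k\epsilon}z$ is defined, so it lies outside $U_\epsilon$. The map $F^{k\epsilon}$ preserves $\mu$ on its domain. Summing over $k$ gives $\mu(\FF\setminus\Omega)\leq C(2T/\epsilon+3)\epsilon^2\leq CT\epsilon$. Letting $\epsilon\to0$ proves the claim about orbits.

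For $z\in\Omega$ and $w=(s,y)\in Q$, let $z\cdot w$ be the image of $F^sz$ under the time one map of $y_1B_2+\dots+y_{d-1}B_d$. By Lemma~\ref{lem:balls} and uniqueness of integral curves, this point is defined and equals $(F^{k\epsilon}z)\cdot(s-k\epsilon,y)$ for any $k$ with $|s-k\epsilon|<\epsilon$. This gives \eqref{eq:develop}. The remaining claims hold because $z\mapsto z\cdot w$ is a composition of two partially defined flows of smooth measure preserving vector fields.
\end{proof}

For $f\in C_c^\infty(\Omega)$ and $w\in Q$, define $f^w$ by $f^w(z\cdot w)=f(z)$ for $z\in\Omega$, and $f^w=0$ outside $\Omega\cdot w$. For $K\in C_c^\infty(Q)$ let
$$
K*f=\int_QK(w)f^w\,dw\,.
$$

\begin{lem}\label{lem:conv}
We have $K*f\in C_c^\infty(\FF)$,
\begin{equation}\label{eq:conv}
\|K*f\|\leq\|K\|_{L^1}\|f\|\quad\text{and}\quad B_j(K*f)=(\partial_{w_j}K)*f\,.
\end{equation}
Moreover, for every Lipschitz function $h$,
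\begin{equation}\label{eq:pair}
\Big|\ip{K*f}{h}-\int_QK(s,y)\ip{f}{h\circ F^s}\,ds\,dy\Big|\leq C\sqrt\epsilon\,\|K\|_{L^1}\|f\|\,\|h\|_\Lip.
\end{equation}
\end{lem}

\begin{proof}
The map $(z,w)\mapsto(z\cdot w,w)$ is a diffeomorphism of $\Omega\times Q$ onto an open subset of $\FF\times Q$, and it sends $\supp f\times Q$ to a closed subset of $\FF\times Q$. So $f^w(z)$ is smooth in $(z,w)$, and $K*f$ is smooth with compact support. The norm bound follows from $\|f^w\|=\|f\|$. Differentiating $f^w(z\cdot w)=f(z)$ in $w_j$ gives $B_jf^w=-\partial_{w_j}f^w$, and an integration by parts in $w$ completes the proof of \eqref{eq:conv}.

Next, $\ip{f^w}{h}=\int_\Omega f(z)\overline{h(z\cdot w)}\,d\mu(z)$. Let $w=(s,y)$. Outside a set of $z$ of measure at most $C\epsilon$, the position of $F^sz$ is farther than $\epsilon$ from the boundary of its cell. For these $z$ we have $|h(z\cdot w)-h(F^sz)|\leq\epsilon\|h\|_\Lip$. Hence
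$$
\int_\Omega|h(z\cdot w)-h(F^sz)|^2d\mu(z)\leq C\epsilon\|h\|_\Lip^2,
$$
and \eqref{eq:pair} follows by the Cauchy--Schwarz inequality.
\end{proof}

\section{Some preparatory results}\label{sec:prep}

\subsection{From the flux to the Fourier modes}

\begin{lem}\label{lem:flux}
Fix $j$. Let $u\in C_c^\infty(\FF)$, $\lambda\in\R$ and $\Psi>0$ satisfy
$$
\sup_m|E_m(u)|+|\lambda|\,\|u\|\,\|X_\lambda u\|\leq\Psi.
$$
Then for all $m\in\Z$,
$$
D_m(u)\leq\Psi+2\big(\lambda^2\|u\|^2\big)^{2/3}\Psi^{1/3}.
$$
\end{lem}

\begin{proof}
Write $q=X_\lambda u$, $D_m=D_m(u)$ and $E_m=E_m(u)$. By \eqref{eq:eta},
\begin{gather*}
(Xu)_m=\eta_+u_{m-1}+\eta_-u_{m+1}=q_m+i\lambda u_m,\\
(-iYu)_m=\eta_+u_{m-1}-\eta_-u_{m+1}.
\end{gather*}
Let $c_m=\re\ip{iu_m}{\eta_+u_{m-1}}$. By \eqref{eq:eta} again, $\re\ip{iu_m}{\eta_-u_{m+1}}=c_{m+1}$ and $\|\eta_-u_{m+1}\|^2=D_{m+1}$. Therefore
$$
\re\ip{q_m}{(-iYu)_m}=D_{m-1}-D_{m+1}-\lambda(c_m-c_{m+1}).
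$$
Since $D_k$ and $c_k$ tend to zero as $k\to+\infty$, summing over the indices from $m$ on gives
\begin{equation}\label{eq:telescope}
E_m=D_{m-1}+D_m-\lambda c_m\,.
\end{equation}

We draw two conclusions. First,
$$|\lambda c_m|\leq|\lambda|\,\|u_m\|D_{m-1}^{1/2}\leq D_{m-1}+\tfrac14\lambda^2\|u_m\|^2,$$
so that
\begin{equation}\label{eq:crude}
D_m\leq\Psi+\tfrac14\lambda^2\|u_m\|^2.
\end{equation}
Second,
\begin{align*}
\lambda(c_m+c_{m+1})&=\re\ip{i\lambda u_m}{(Xu)_m}\\
&=\|(Xu)_m\|^2-\|q_m\|^2-\re\ip{i\lambda u_m}{q_m}\\
&\leq2D_{m-1}+2D_{m+1}+|\lambda|\,\|u\|\,\|q\|.
\end{align*}
Adding \eqref{eq:telescope} for $m$ and $m+1$, we obtain
\begin{equation}\label{eq:convex}
2D_m-D_{m-1}-D_{m+1}\leq E_m+E_{m+1}+|\lambda|\,\|u\|\,\|q\|\leq2\Psi.
\end{equation}

Thus the sequence $k\mapsto D_{m+k}+\Psi k^2$ is convex, and its value at $0$ is at most its average over $|k|\leq N$. By \eqref{eq:crude}, for every integer $N\geq0$,
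$$
D_m\leq\Psi+\frac{\lambda^2\|u\|^2}{4(2N+1)}+\Psi N^2.
$$
Take $N=\lfloor t\rfloor$, where $t^3=\lambda^2\|u\|^2/\Psi$. Since $2N+1\geq t$, the right side is at most $\Psi+2\Psi t^2$.
\end{proof}

\subsection{A Poincar\'e inequality}

\begin{lem}\label{lem:poincare}
Let $u\in C_c^\infty(\FF)$ and let $\|h\|_\Lip\leq1$. Then:
\begin{enumerate}[label=(\roman*)]
\item $|\ip{Xu}{h}|\leq C\Theta(u)$;
\item if $\bar h=0$, then $|\ip uh|\leq C\Theta(u)$;
\item if $h\perp\II$, then $|\ip uh|\leq C\big(\ell(\rho)\Theta(u)+\rho\|u\|\big)$ for all $\rho\in(0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Theta=\Theta(u)$. Let $H^1$ be the Sobolev space of $G$ for a bi-invariant Riemannian metric, and let $H^{-1}\supset L^2(G)$ be its dual. Each $L_\gamma$ is an isometry of both spaces. The norms of $h$ in $L^2(M;H^1)$ and of $\bar h$ in $H^1$ are at most $C$.

Let $b\in L^2(M;H^1)$ and $j\geq2$, and take modes in the plane of $e_1,e_j$. Every mode of $B_1u$ and of $B_ju$ has norm at most $2\Theta$. Also
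$$
\sum_m\|b_m\|\leq C\Big(\sum_m(1+m^2)\|b_m\|^2\Big)^{1/2}\leq C\|b\|_{L^2(M;H^1)}.
$$
Hence $|\ip{B_ju}{b}|\leq C\Theta\|b\|_{L^2(M;H^1)}$ for all $1\leq j\leq d$. This proves~(i).

On each cell $\partial_{x_k}=\sum_jg_{kj}B_j$, and multiplication by $g_{kj}$ is bounded on $H^1$. By duality, the smooth map $x\mapsto u(x,\cdot)$ satisfies $\|\nabla_xu\|_{L^2(\Delta;H^{-1})}\leq C\Theta$ for every cell $\Delta$. The Poincar\'e and trace inequalities on a convex polytope hold for functions with values in a Hilbert space, as one sees by expanding in an orthonormal basis. So the average $u_\Delta$ of $u(x,\cdot)$ over $x\in\Delta$ satisfies
$$
\|u-u_\Delta\|_{L^2(\Delta;H^{-1})}+\|u-u_\Delta\|_{L^2(\partial\Delta;H^{-1})}\leq C\Theta.
$$
For $x$ in a facet $\Phi$ of $\Delta$ we have $u(x,\cdot)=L_{\gamma_\Phi}u(\tau_\Phi x,\cdot)$. It follows that $\|u_\Delta-L_{\gamma_\Phi}u_{\Delta'}\|_{H^{-1}}\leq C\Theta$. Let $\psi=u_{\Delta_0}$ for a fixed cell $\Delta_0$. Using chains of cells with $\gamma_\Phi=\mathrm{Id}$, we find that every $u_\Delta$ is within $C\Theta$ of $\psi$ in $H^{-1}$. Hence
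\begin{equation}\label{eq:psi}
\|u-\psi\|_{L^2(M;H^{-1})}\leq C\Theta,\qquad\|\psi-L_\gamma\psi\|_{H^{-1}}\leq C\Theta\ \text{ for }\gamma\in S.
\end{equation}
Also $\|\psi\|_{L^2(G)}\leq C\|u\|$. The first bound in \eqref{eq:psi} gives $|\ip uh-\ip\psi{\bar h}|\leq C\Theta$, which proves (ii).

If $h\perp\II$, then \eqref{eq:proj} vanishes, so
$$\ip\psi{\bar h}=\int_{\overline\Gamma}\ip\psi{\bar h-L_\gamma\bar h}\,d\gamma.$$
Given $\gamma\in\overline\Gamma$, choose a product $\gamma'$ of $\ell(\rho)$ elements of $S$ within distance $\rho$ of $\gamma$. Then $|\ip\psi{L_{\gamma'}\bar h-L_\gamma\bar h}|\leq C\rho\|u\|$. By \eqref{eq:psi} and the triangle inequality,
$$
|\ip\psi{\bar h-L_{\gamma'}\bar h}|=|\ip{\psi-L_{\gamma'}^{-1}\psi}{\bar h}|\leq C\ell(\rho)\Theta.
$$
This proves (iii).
\end{proof}

\subsection{Some spectral results}
The next two lemmas are standard; for the second compare \cite{La}. We include the short proofs.

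\begin{lem}\label{lem:tail}
If $\|h\|_\Lip\leq1$ and $\Lambda\geq2$, then $\sigma_h(\{|\xi|\geq\Lambda\})\leq C/\Lambda$.
\end{lem}

\begin{proof}
For $0\leq t\leq1$, the points within distance $t$ of the boundary of their cell have measure at most $Ct$. So $\|h\circ F^t-h\|^2\leq Ct$. Averaging over $t\in[0,2/\Lambda]$ gives
$$
2\int\Big(1-\frac{\sin(2\xi/\Lambda)}{2\xi/\Lambda}\Big)d\sigma_h(\xi)\leq\frac C\Lambda\,.
$$
The integrand is non-negative, and at least $1/2$ for $|\xi|\geq\Lambda$.
\end{proof}

\begin{lem}\label{lem:spectral}
Suppose that $\sigma_h$ gives mass at most $a$ to every interval of radius $1/T$. Then for all $\lambda\in\R$ and $\|f\|\leq1$,
$$
\frac1T\int_0^T|\ip{h\circ F^t}{f}|^2dt+\Big\|\frac1T\int_0^Te^{-i\lambda t}\,h\circ F^t\,dt\Big\|^2\leq Ca.
$$
\end{lem}

\begin{proof}
Let $k(\xi)=(1+T^2\xi^2)^{-1}$. Splitting $\R$ into intervals of radius $1/T$ shows that $\int k(\xi-\lambda)\,d\sigma_h(\xi)\leq Ca$ for all $\lambda$. This bounds the second term, because $|\frac1T\int_0^Te^{it\xi}dt|^2\leq5k(\xi)$.

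By the spectral theorem, $\ip{h\circ F^t}f=\int e^{it\xi}\phi(\xi)\,d\sigma_h(\xi)$ for some $\phi$ with $\|\phi\|_{L^2(\sigma_h)}\leq1$. So the first term is at most
$$
\frac eT\int_\R e^{-|t|/T}|\ip{h\circ F^t}{f}|^2dt=2e\iint k(\xi-\xi')\phi(\xi)\overline{\phi(\xi')}\,d\sigma_h(\xi)\,d\sigma_h(\xi').
$$
This is at most $Ca$, since $2|\phi(\xi)\phi(\xi')|\leq|\phi(\xi)|^2+|\phi(\xi')|^2$.
\end{proof}

\section{The key proposition}\label{sec:key}

We now construct the function $u$ described in Section~\ref{subsec:outline}.

\begin{prop}\label{prop:key}
Let $\|h\|_\Lip\leq1$, $T\geq16$ and $|\lambda|\leq\sqrt T$. Set
$$
a=\sigma_h([\lambda-1/T,\lambda+1/T]),\qquad n=\lfloor\tfrac12\log_2T\rfloor.
$$
There is $u\in C_c^\infty(\FF)$ such that:
\begin{enumerate}[label=(\Alph*)]
\item $\|u\|\leq\sqrt a$ and $\re\ip uh\geq a/4$;
\item $\|X_\lambda u\|\leq C/(n\sqrt T)$;
\item $|E_m(u)|\leq C/\sqrt n$ for all $m\in\Z$ and all $j\in\{2,\dots,d\}$.
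\end{enumerate}
\end{prop}

The gain in (C) comes from the following lemma, which we prove at the end of the section.

\begin{lem}\label{lem:scales}
Fix $j$. Let $A>0$, $0<\delta\leq1$, $T_0\geq\max\{1,|\lambda|\}$ and $T_k=2^kT_0$. Suppose that $u^1,\dots,u^n\in C_c^\infty(\FF)$ satisfy
\begin{equation}\label{eq:scales}
\|X_\lambda^{p}\,Y^{p'}u^k\|\leq A\,T_k^{-p}\,(T_k/\delta)^{p'}\qquad\text{for }p,p'\in\{0,1,2\}.
\end{equation}
Then $u=\frac1n\sum_ku^k$ satisfies $|E_m(u)|\leq6A^2/(\delta\sqrt n)$ for all $m\in\Z$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:key} assuming Lemma \ref{lem:scales}]
If $a=0$ take $u=0$. Otherwise $0<a\leq\|h\|^2\leq1$. Let $J=[\lambda-1/T,\lambda+1/T]$, and let $f$ be the image of $h$ under the spectral projection of $J$. Thus
$$
\|f\|^2=a,\qquad\ip f{h\circ F^s}=\int_Je^{-is\xi}d\sigma_h(\xi).
$$
Let $\delta=c_0a$, where $c_0\in(0,1)$ depends only on $M$ and is chosen below. For $1\leq k\leq n$ put
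$$
T_k=2^k\sqrt T\leq T,\qquad\epsilon_k=\delta/T_k,\qquad\Omega_k=\Omega(T_k,\epsilon_k).
$$
By Lemma~\ref{lem:tubes}, $\mu(\FF\setminus\Omega_k)\leq C\delta$. Since $\Omega_k$ is open, we can choose $f_k\in C_c^\infty(\Omega_k)$ with $\|f_k\|\leq\sqrt a$ and $\|f_k-1_{\Omega_k}f\|\leq\delta$.

Fix smooth, even, non-negative functions $\kappa$ on $\R$ and $\chi$ on $\R^{d-1}$, of integral one and compactly supported in the open unit balls. Define
$$
K_k(s,y)=e^{i\lambda s}\,\frac{\kappa(s/T_k)}{T_k}\,\frac{\chi(y/\epsilon_k)}{\epsilon_k^{d-1}},\qquad u^k=K_k*f_k,\qquad u=\frac1n\sum_{k=1}^nu^k.
$$

We first prove (A). By \eqref{eq:conv}, $\|u^k\|\leq\sqrt a$. Since $|h|\leq1$, for every $s$ we have
$$
|\ip{f_k-f}{h\circ F^s}|\leq\delta+\int_{\FF\setminus\Omega_k}|f|\,d\mu\leq\delta+C\sqrt{a\delta}.
$$
Together with \eqref{eq:pair} and $\epsilon_k\leq\delta$, this shows that $\ip{u^k}h$ differs by at most $\delta+C\sqrt{a\delta}=(c_0+C\sqrt{c_0})\,a$ from
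$$
\int K_k(s,y)\ip f{h\circ F^s}\,ds\,dy=\int_J\int_{-1}^1\kappa(s)\cos\big(T_k(\xi-\lambda)s\big)\,ds\,d\sigma_h(\xi).
$$
On $J$ we have $T_k|\xi-\lambda|\leq1$, so the last integral is at least $a\cos1>a/2$. We choose $c_0$ so that $c_0+C\sqrt{c_0}\leq1/4$. Then $\re\ip{u^k}h\geq a/4$ for all $k$, and (A) follows.

By \eqref{eq:conv}, the operator $X_\lambda$ acts on the kernel as $\partial_s-i\lambda$, so it differentiates only the factor $\kappa(s/T_k)$. For $j\geq2$ the operator $B_j$ differentiates only $\chi(y/\epsilon_k)$. Hence \eqref{eq:scales} holds for every $j$, with $T_0=\sqrt T$ and $A=C\sqrt a$. In particular $\|X_\lambda u\|\leq\frac Cn\sum_kT_k^{-1}$, which gives (B). Lemma~\ref{lem:scales} gives $|E_m(u)|\leq Ca/(\delta\sqrt n)=C/(c_0\sqrt n)$, which is (C).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scales}]
Let $q^l=X_\lambda u^l$ and $R^k=\sum_{l<k}q^l$. Then
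$$
n^2|E_m(u)|\leq\sum_{k\leq l}|\ip{\Pi_mq^l}{Yu^k}|+\sum_k|\ip{\Pi_mR^k}{Yu^k}|.
$$
By \eqref{eq:scales} the first sum is at most
\begin{equation}\label{eq:first sum}
\sum_{k\leq l}\frac A{T_l}\cdot\frac{AT_k}\delta=\frac{A^2}\delta\sum_{k\leq l}2^{k-l}\leq\frac{2nA^2}\delta\,.
\end{equation}

In the second sum we integrate by parts:
$$|\ip{\Pi_mR^k}{Yu^k}|=|\ip{Y\Pi_mR^k}{u^k}|\leq A\|Y\Pi_mR^k\|.$$
By \eqref{eq:eta} we have $\eta_\pm\Pi_m=\Pi_{m\pm1}\eta_\pm$, and so
$$
\|Y\Pi_mR^k\|\leq\|\eta_+R^k\|+\|\eta_-R^k\|\leq\|XR^k\|+\|YR^k\|.
$$
Since $T_0\geq\max\{1,|\lambda|\}$,
$$
\|Xq^l\|\leq\|X_\lambda q^l\|+|\lambda|\,\|q^l\|\leq\frac A{T_l^2}+\frac{A|\lambda|}{T_l}\leq2^{1-l}A.
$$
Thus $\|XR^k\|\leq2A$. The functions $Yq^l$ are almost orthogonal: for $l\leq l'$,
$$
|\ip{Yq^l}{Yq^{l'}}|=|\ip{Y^2q^l}{q^{l'}}|\leq\frac{AT_l}{\delta^2}\cdot\frac A{T_{l'}}=\frac{A^2}{\delta^2}\,2^{l-l'}.
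$$
Summing over $l$ and $l'$ gives $\|YR^k\|^2\leq4nA^2/\delta^2$. Therefore $\|Y\Pi_mR^k\|\leq4A\sqrt n/\delta$, and the second sum is at most $4n^{3/2}A^2/\delta$. Adding \eqref{eq:first sum} and dividing by $n^2$ proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\|h\|_\Lip\leq1$. Let $a=\sigma_h([\lambda-1/T,\lambda+1/T])$. Since $a\leq1$, we may also assume that $T\geq16$. If $|\lambda|>\sqrt T$, then Lemma~\ref{lem:tail} with $\Lambda=\sqrt T/2$ gives $a\leq C/\sqrt T$, which is more than enough.

Suppose that $|\lambda|\leq\sqrt T$, and let $u$ and $n$ be as in Proposition~\ref{prop:key}. Note that $n$ is comparable to $\log T$. By (A) and (B), $|\lambda|\,\|u\|\,\|X_\lambda u\|\leq C/n$. So by (C), Lemma~\ref{lem:flux} applies for every $j$ with $\Psi=Cn^{-1/2}$. As $\|u\|^2\leq a$, it gives
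\begin{equation}\label{eq:Theta}
\Theta(u)\leq C\big(n^{-1/4}+|\lambda|^{2/3}a^{1/3}n^{-1/12}\big).
\end{equation}

Assume first that $|\lambda|\geq1$. We have $i\lambda u=Xu-X_\lambda u$. By (A), (B), Lemma~\ref{lem:poincare}~(i) and \eqref{eq:Theta},
$$
\frac a4\leq|\ip uh|\leq\frac{C\Theta(u)+\|X_\lambda u\|}{|\lambda|}\leq C\big(n^{-1/4}+a^{1/3}n^{-1/12}\big).
$$
One of the two terms on the right is at least $a/8$, and in either case $a\leq Cn^{-1/8}$.

Assume now that $|\lambda|\leq1$. If $\bar h=0$, then Lemma~\ref{lem:poincare}~(ii) and \eqref{eq:Theta} give the same bound on $a/4$, so again $a\leq Cn^{-1/8}$. In general, Lemma~\ref{lem:poincare}~(iii) gives
$$
\frac a4\leq C\big(\ell(\rho)\,n^{-1/4}+\ell(\rho)\,a^{1/3}n^{-1/12}+\rho\sqrt a\big).
$$
One of the three terms is at least $a/12$, so
$$
a\leq C\max\big\{\ell(\rho)\,n^{-1/4},\ \ell(\rho)^{3/2}n^{-1/8},\ \rho^2\big\}.
$$
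Since $\ell(\rho)\geq1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
Let $h\perp\II$ be Lipschitz. In Theorem~\ref{thm:main} let $T\to\infty$ and then $\rho\to0$. We find that $\sigma_h$ has no atoms, so $h$ is orthogonal to every eigenfunction. Lipschitz functions are dense in $L^2(\FF)$, and they are preserved by the projection \eqref{eq:proj}. So such functions $h$ are dense in $\II^\perp$, and every eigenfunction lies in $\II$.
\end{proof}

\section{Proofs of Theorems \ref{thm:billiard} and \ref{thm:rate}}\label{sec:billiard}

\subsection{Reflection groups}
For a unit vector $\mathbf n$ let $s_{\mathbf n}=\mathrm{Id}-2\mathbf n\mathbf n^t$ be the corresponding reflection. It preserves a subspace $W$ if and only if $\mathbf n\in W$ or $\mathbf n\in W^\perp$. The following lemma is due to M.~Eaton and M.~Perlman \cite{EP}. We include a proof.

\begin{lem}\label{lem:dense}
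An infinite irreducible subgroup of $O(d)$ generated by reflections is dense in $O(d)$.
\end{lem}

\begin{proof}
Let $\mathfrak h\neq0$ be the Lie algebra of the closure of the group. Write $b\wedge b'=bb'^t-b'b^t$, and for a subspace $W$ let $\mathfrak{so}(W)$ be the span of the $b\wedge b'$ with $b,b'\in W$. Call $\mathbf n$ a root if $s_{\mathbf n}$ is in the group. By irreducibility the roots span $\R^d$.

Take $Z\in\mathfrak h\setminus\{0\}$ and a root $\mathbf n$ with $Z\mathbf n\neq0$. Then $\mathfrak h$ contains $s_{\mathbf n}Zs_{\mathbf n}-Z=2\,\mathbf n\wedge Z\mathbf n$, which is non-zero because $Z\mathbf n\perp\mathbf n$. So $\mathfrak{so}(W)\subset\mathfrak h$ for some $W$ of dimension at least two. Choose such a $W$ of maximal dimension.

If $W\neq\R^d$, there is a root $\mathbf n$ with $W':=s_{\mathbf n}W\neq W$, and $\mathfrak{so}(W')\subset\mathfrak h$. Pick a unit vector $e\in W\cap\mathbf n^\perp\subset W\cap W'$. Then $e\wedge b\in\mathfrak h$ for all $b\in W+W'$. Since $[e\wedge b,e\wedge b']=-b\wedge b'$ for $b,b'\perp e$, we get $\mathfrak{so}(W+W')\subset\mathfrak h$, which contradicts maximality. So the closure contains $SO(d)$. It also contains a reflection, so it is $O(d)$.
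\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:billiard}]
Assume (3). By Lemma~\ref{lem:dense}, $\II$ consists of the constants. By Theorem~\ref{thm:eigen} the frame flow has no other eigenfunctions, so it is weakly mixing. The billiard flow is a factor of it, which gives (1). Clearly (1) implies (2).

If (3) fails, there is a non-constant continuous $\Gamma_P$-invariant function of $v\in S^{d-1}$. Indeed, take the distance to an orbit if $\Gamma_P$ is finite, and the length of the projection to a non-zero proper invariant subspace if $\Gamma_P$ is reducible. This function is invariant under the billiard flow, so (2) fails.
\end{proof}

\subsection{Rates}
We use the following estimate of Solovay--Kitaev type.

\begin{thm}[Varj\'u {\cite[Lemma 5 and Theorem 6]{Var}}]\label{thm:SK}
Let $H$ be a compact connected semisimple Lie group with a bi-invariant Riemannian metric. Let $S_0\subset H$ be a finite set which contains the identity and generates a dense subgroup. There is $C_0>0$ such that, for all $0<\rho\leq1$, the products of at most $C_0\log^3(2/\rho)$ elements of $S_0$ are $\rho$-dense in $H$.
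\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We regard $h$ and $f$ as functions on $\FF$ by means of the factor map. This preserves inner products and does not increase the Lipschitz norm. We may assume that $\|h\|_\Lip\leq1$ and $T\geq3$. By Lemma~\ref{lem:spectral}, it suffices to show that $\sigma_h$ gives mass at most $C(\log T)^{-\nu}$ to each interval of radius $1/T$.

In case (c) we have $\bar h=0$, and this is the last statement of Theorem~\ref{thm:main}. In cases (a) and (b), $\Gamma_P$ is dense in $O(d)$, so $h\perp\II$. It remains to bound $\ell(\rho)$ and to choose $\rho$.

In case (a), the products of two reflections from $S$ generate $\Gamma_P\cap SO(d)$, which is dense in the semisimple group $SO(d)$. By Theorem~\ref{thm:SK}, and using one more reflection to reach the other component of $O(d)$, we get $\ell(\rho)\leq C\log^3(2/\rho)$. With $\rho=(\log T)^{-1/16}$, Theorem~\ref{thm:main} gives the bound
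$$C(\log T)^{-1/8}(1+\log\log T)^{9/2}\leq C(\log T)^{-1/9}.$$

In case (b), the rotation by $2\pi\alpha$ is a product of two elements of $S$. Let $N\geq1$ be an integer. By Dirichlet's theorem there are coprime integers $p$, $q$ with $1\leq q\leq N$ and $|q\alpha-p|\leq1/N$. The hypothesis on $\alpha$ gives $q\geq(cN)^{1/\beta}$. For $0\leq k<q$ the point $k\alpha$ is within $1/N$ of $kp/q$, so these points are $2/q$-dense modulo one. Hence $\ell(\rho)\leq C\rho^{-\beta}$. Choose $\rho$ with $\rho^2=(\log T)^{-1/(8+6\beta)}$. Then $\rho^{-3\beta/2}(\log T)^{-1/8}=\rho^2$, and Theorem~\ref{thm:main} gives the required bound.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
We check condition (3) of Theorem~\ref{thm:billiard} by means of two observations. First, the normals to the faces of $P$ span $\R^d$, so $\Gamma_P$ is irreducible if any two normals are joined by a chain of normals in which consecutive ones are not orthogonal. Second, if $\theta\in\pi\mathbb Q$, then $4\cos^2\theta$ is an algebraic integer. So $\Gamma_P$ is infinite if two normals make an angle $\theta$ for which $4\cos^2\theta$ is rational but not an integer.

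For the dihedral angles of the tetrahedron, octahedron, dodecahedron and icosahedron, $4\cos^2\theta$ equals $4/9$, $4/9$, $4/5$ and $20/9$ respectively. For the regular simplex it equals $4/d^2$. Both observations apply, which proves (1).

Let $0\leq x_1\leq\dots\leq x_N\leq1$ be the positions of the masses. In the coordinates $\sqrt{m_k}\,x_k$, the motion at fixed energy is the billiard flow, at constant speed, in a simplex whose faces have the normals
$$
\mathbf n_0=e_1,\qquad \mathbf n_k=\frac{e_{k+1}}{\sqrt{m_{k+1}}}-\frac{e_k}{\sqrt{m_k}}\quad(1\leq k<N),\qquad \mathbf n_N=e_N.
$$
Consecutive normals are not orthogonal, so the group is irreducible. For $1\leq k<N$ let $t_k=m_{k+1}/(m_k+m_{k+1})$, and let $\theta_k$ be the angle between $\mathbf n_{k-1}$ and $\mathbf n_k$. Then
\begin{equation}\label{eq:masses}
\cos^2\theta_1=t_1,\qquad\cos^2\theta_k=(1-t_{k-1})\,t_k\quad(2\leq k<N).
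\end{equation}
Under the hypothesis of (2), $4t_1$ is rational but not an integer. This proves (2).

For each $N\geq3$, Coxeter's classification \cite[Chapter 2]{Hum} shows that there are only finitely many finite irreducible reflection groups in $O(N)$ up to conjugacy. So if the group is finite, the angles $\theta_k$ belong to a finite set depending only on $N$. By \eqref{eq:masses} these angles determine the $t_k$, and hence the ratios of the masses. This proves (3).
\end{proof}

\end{document}
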